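\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ch}{\mathsf{c}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{A local limit theorem with essentially sharp rate\\
for weakly asymmetric exclusion\\ approximations of the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
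\maketitle

\begin{abstract}
Bertini and Giacomin proved in 1997 that the height function of the weakly
asymmetric simple exclusion process converges in law to the solution of the KPZ
equation. Their theorem leaves open how large the weak error is and whether the
individual probabilities of the height converge. We answer both questions on the
circle at half filling. If $\eps$ is the mesh size, then the rescaled joint
probability mass function of the heights at finitely many distinct times differs
from the KPZ density by at most $C\eps^{1-\kappa}$, for every $\kappa>0$. Hence the
law of these heights is within $C\eps^{1-\kappa}$ in total variation of the law of
the rounded KPZ heights, although the possible values are $2\sqrt\eps$ apart. The
initial data need no regularity, and the exponent $1$ cannot be increased. The proof
carries the semilinear integrated counterparts of Jentzen and Kurniawan over from
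numerical schemes to a particle system, and combines them with an energy estimate
for the characteristic function of the height.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

The subject of this article is the accuracy with which the KPZ equation describes
the law of the weakly asymmetric simple exclusion process (WASEP). Convergence in
law was proved by Bertini \& Giacomin~\cite{BG} by means of G\"artner's
transform~\cite{Gaertner}. It has since been extended to step initial data, where
the limit law can be computed (see \cite{ACQ,SS}), and to many other particle
systems (see, e.g., \cite{DT,GJ,GP}). Huang, Matetski \& Weber~\cite{HMW} give a
proof on the circle by regularity structures. These results are qualitative.
Quantitative results exist for neighbouring problems. Gess \&
Konarovskyi~\cite{GK1,GK2} obtain weak rates for the Gaussian fluctuations of
symmetric exclusion, and Gerencs\'er, Hsu \& Steele~\cite{GHS} determine the rate of
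strong convergence for regularizations of the noise in the KPZ equation. For
numerical approximations of stochastic evolution equations with multiplicative
noise, Conus et al.~\cite{CJK} and Jentzen \& Kurniawan~\cite{JK} prove weak rates
which are twice the strong rates. For the Bertini--Giacomin limit we have found in
the literature neither a weak convergence rate nor a local limit theorem. This
article provides both.

We work in the following setting. Let $\T=\R/\Z$, let $T\in(0,\infty)$, and for even
$N\ge4$ let $\eps=1/N$, $\lambda=\sqrt\eps$, $\ch=\cosh\lambda$, and
$\Lambda=\eps\Z/\Z$. A \emph{height function} is a map $h\colon\Lambda\to\Z$ with
$h(0)\in2\Z$ and $|h(x+\eps)-h(x)|=1$ for all $x$. Let $(h_t)_{t\ge0}$ be the Markov
process in which each local minimum is raised by $2$ at rate
$\frac12\eps^{-2}e^{-\lambda}$ and each local maximum is lowered by $2$ at rate
$\frac12\eps^{-2}e^{\lambda}$. The increments of $h_t$ form the WASEP with $N/2$
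particles on $N$ sites. For a deterministic $a_\eps\in\R$ let
\begin{equation}
  H_t(x)=\lambda h_t(x)+\eps^{-2}(\ch-1)t+a_\eps,\qquad Z_t(x)=e^{H_t(x)} .
\end{equation}
Functions on $\Lambda$ are extended to $\T$ as constants on the cells
$[x-\frac\eps2,x+\frac\eps2)$. Let $g_t$ be the kernel of $e^{t\partial_x^2/2}$ on
$\T$, let $\zeta\colon\T\to(0,\infty)$ be a measurable function, which may be random
and may depend on $N$, and let $\xi$ be a space-time white noise. The pair
$(h_0,\zeta)$, the clocks which drive $h$, and $\xi$ are independent. Let $\cZ$ be
the mild solution of
\begin{equation}
\label{eq:SHE}
  \partial_t\cZ=\tfrac12\partial_x^2\cZ+\cZ\xi,\qquad \cZ_0=\zeta .
\end{equation}
It is strictly positive (see Mueller~\cite{Mueller}, and \cite{GuK} for the circle),
and $\log\cZ$ is the Cole--Hopf solution of the KPZ equation. We assume for every
$p\in[2,\infty)$ that
\begin{equation}
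\label{eq:initial}
  \sup_N\Big(\E\big[e^{p\sup|H_0|+p\sup|\log\zeta|}\big]
  +\sup_{t\in(0,T],\,x\in\T}\big(1+\tfrac{\sqrt t}{\eps}\big)
  \big\|g_t*(Z_0-\zeta)(x)\big\|_{L^p(\P)}\Big)<\infty .
\end{equation}
The second summand vanishes if both models start from the same data. For times
$T_1,\dots,T_m\in(0,T]$ and points $x_1,\dots,x_m\in\Lambda$ we write
\[
  \bH^\eps=\big(H_{T_i}(x_i)\big)_{i\le m},\qquad
  \bH=\big(\log\cZ_{T_i}(x_i)\big)_{i\le m}.
\]
The vector $\bH^\eps$ takes values in a deterministic translate $\Gamma$ of
$2\sqrt\eps\,\Z^m$. We denote by $[\bH]$ the point of $\Gamma$ closest to $\bH$.

\begin{theorem}
\label{thm:main}
Assume the above setting and let $m\in\N$, $0<T_1<\dots<T_m\le T$, and $\kappa>0$.
Then $\bH$ has a smooth density $f$, and there is a $C\in\R$ such that the following
holds for all even $N\ge4$ and all $x_1,\dots,x_m\in\Lambda$.
\begin{enumerate}[(i)]
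\item We have
\begin{equation}
\label{eq:LLT}
  \sup_{r\in\Gamma}\big|(2\sqrt\eps)^{-m}\,\P(\bH^\eps=r)-f(r)\big|\le C\eps^{1-\kappa}.
\end{equation}
\item Every function $\varphi\colon\Gamma\to[-1,1]$ satisfies
$|\E[\varphi(\bH^\eps)]-\E[\varphi([\bH])]|\le C\eps^{1-\kappa}$.
\item If $m=1$, then the Kolmogorov distance between $\bH^\eps$ and $\bH$ differs
from $\sqrt\eps\,\max f$ by at most $C\eps^{1-\kappa}$.
\end{enumerate}
\end{theorem}

Some remarks on Theorem~\ref{thm:main} are in order. The rate is essentially sharp:
by Corollary~\ref{cor:lower}, for flat initial data and all $T_1$ outside a discrete
set, \eqref{eq:LLT} fails with any exponent larger than $1$. Item~(iii) shows that
the Kolmogorov distance has exact order $\sqrt\eps$ and that its leading term is
caused by rounding alone. A pathwise comparison of the two models cannot be more
accurate than the spacing $2\sqrt\eps$, so a bound on the strong error does not
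resolve single points of $\Gamma$. Item~(ii) is an analogue, for a particle system
and a singular SPDE, of the theorem of Bally \& Talay~\cite{BT} on weak order one
for measurable test functions. We do not treat the real line or other particle
densities. Coinciding times are covered for smooth test functions
(Proposition~\ref{prop:weak}), but not in Theorem~\ref{thm:main}.

We now describe the proof. It compares the characteristic functions of $\bH^\eps$
and $\bH$, by different methods at low and at high frequencies. At low frequencies
we use the key idea of Jentzen \& Kurniawan~\cite{JK}. They insert, between a scheme
and the exact solution, a \emph{semilinear integrated counterpart}. This process is
driven by the forcing terms of the scheme but propagated by the exact semigroup. It
is compared with the solution through the backward Kolmogorov equation and with the
scheme through the mild It\^o formula of \cite{DJR}, so that the scheme is never
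differentiated with respect to its noise. This makes the idea applicable to WASEP.
The process $Z$ solves a discrete heat equation driven by jump martingales $M$, and
we introduce
\begin{equation}
\label{eq:barZ}
  \bar Z_t(x)=g_t*\zeta(x)+\int_0^t\big\langle g_{t-r}(x-\cdot),dM_r\big\rangle .
\end{equation}
As \eqref{eq:SHE} is linear, its Kolmogorov function can be written in terms of an
independent backward solution. The weak error then reduces to the defect $Q-\bar
Z^2$, where $Q$ is the density of the bracket of $M$. In contrast with a numerical
scheme, this defect is of order one. However, its conditional expectation given the
state a time $d$ earlier is of order $\eps/\sqrt d$ up to logarithms
(Proposition~\ref{prop:defect}), while the argument of the test function moves by
$\sqrt d$ in that time. Every dyadic scale therefore contributes about $\eps$.

At high frequencies we show that the law of $\bH^\eps$ is smooth down to the lattice
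scale. A finite sequence of flips can raise the whole height function by $2$. This
forces the Fourier modes of the height to decay at a Gaussian rate in $L^2$ of the
invariant measure (Lemma~\ref{lem:twist}). The initial law may be far from this
measure, but a logarithmic Sobolev inequality shows that, after an event of
negligible probability is removed, the law at positive times has a moderate density
(Lemma~\ref{lem:density}). The general principle that a weak estimate and a
smoothness estimate together give a local limit theorem is classical; see, e.g.,
R\"ollin \& Ross~\cite{RR}.

\subsection{Examples}

\subsubsection{Common initial data}
Let $\zeta=Z_0$. Then \eqref{eq:initial} holds for all deterministic initial data
for which $\sup|H_0|$ is bounded in $N$, however rough they are. It also holds for
the stationary process, in which $a_\eps=0$ and $h_0$ is a simple random walk bridge
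with $h_0(0)=0$.

\subsubsection{Flat initial data}
\label{sec:flat}
Let $\beta=\tanh(\lambda/2)$, $Z_0(x)=1+(-1)^{x/\eps}\beta$, and $\zeta=1$. This is
the zigzag height function, since $(1+\beta)/(1-\beta)=e^\lambda$. The function
$Z_0-1$ is bounded by $\beta$ and has a periodic primitive bounded by $\eps\beta$,
so \eqref{eq:initial} holds. For $m=1$ the density $f$ does not depend on $N$.

\subsection{Notation}

We put $L=\log N$ and $\ell_t=\sqrt t+\eps$. We write $\|\cdot\|_p$ for the norm of
$L^p(\P)$, $|x-y|$ for the distance on $\T$, and $\langle\cdot,\cdot\rangle$ for the
inner product of $L^2(\T)$. Spatial integrals are over $\T$. The operator $\Pi$
averages a function over each cell. Moreover,
$\nabla^\pm u=\eps^{-1}(u(\cdot\pm\eps)-u)$ and
$\Delta_\eps=\eps^{-1}(\nabla^++\nabla^-)$.

We write $a\lesssim b$ if $a\le Cb$ for all sufficiently large $N$. The constant and
the threshold may depend on $T,m,T_1,\dots,T_m$, on the suprema in
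\eqref{eq:initial}, and on exponents such as $p,\kappa,n$. For a random variable,
$X=O(b)$ means $\|X\|_p\lesssim b$ for every $p\in[2,\infty)$. An event is
\emph{overwhelming} if its complement has probability $\lesssim\eps^n$ for every
$n\in\N$.

\subsection{General setting}
\label{sec:setting}

Assume the setting which precedes Theorem~\ref{thm:main}; the times $T_i$ may
coincide. Let $(\mathcal F_t)$ be generated by $(h_0,\zeta)$ and the clocks, let
$\E_s=\E[\,\cdot\,|\mathcal F_s]$, and let $Z_\pm=Z(\cdot\pm\eps)$. Inspection of
local minima, local maxima, and slopes gives G\"artner's equation
\begin{equation}
\label{eq:gaertner}
\begin{gathered}
  dZ=\tfrac12\Delta_\eps Z\,dt+dM,\qquad d\langle M(x)\rangle=\eps^{-1}Q(x)\,dt,\\
  Q=\eps^{-1}\big[\ch\,(Z^2+Z_+Z_-)-Z(Z_++Z_-)\big].
\end{gathered}
\end{equation}
The martingales $M(x)$, $x\in\Lambda$, have no common jumps. They jump at rate
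$\lesssim\eps^{-2}$ by amounts $\lesssim\lambda Z(x)$. As
$Z_\pm/Z\in\{e^\lambda,e^{-\lambda}\}$, we have
\begin{equation}
\label{eq:algebra}
  Z^2+Z_\pm^2=2\ch\,ZZ_\pm .
\end{equation}
Consequently,
\begin{equation}
\label{eq:QWA}
  Q=\ch W+A,\qquad W=\eps\,\nabla^+Z\,\nabla^-Z,\qquad
  A=\frac{2(\ch-1)}{\ch\,\eps}\cdot\frac{Z_+^2+2Z^2+Z_-^2}{4}.
\end{equation}
The prefactor in $A$ is $1+O(\eps)$, and $Q+|W|\lesssim Z^2$. We put
$\langle k_r,dM_r\rangle=\eps\sum_{x\in\Lambda}\Pi k_r(x)\,dM_r(x)$ and define
$\bar Z$ by \eqref{eq:barZ}.

Let $p_t(x,y)$ be the kernel of $e^{t\Delta_\eps/2}$, a step function in both
variables with $\int p_t(x,y)\,dy=1$, and let
$q_t(x,\cdot)=\Pi[g_t(x-\cdot)]$. For $s\le t$ we have $\E_sZ_t=p_{t-s}Z_s$,
$\E_s\bar Z_t=g_{t-s}*\bar Z_s$, and
\begin{equation}
\label{eq:mild}
\begin{aligned}
  Z_t(x)&=\E_sZ_t(x)+\int_s^t\langle p_{t-r}(x,\cdot),dM_r\rangle,\\
  \bar Z_t(x)&=\E_s\bar Z_t(x)+\int_s^t\langle q_{t-r}(x,\cdot),dM_r\rangle .
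\end{aligned}
\end{equation}
If $X,X'$ have representations of this form with deterministic step kernels $k,k'$,
then the mild It\^o formula for their product reads
\begin{equation}
\label{eq:product}
  \E_s[XX']=\E_sX\,\E_sX'+\int_s^t\!\!\int k_r(y)k'_r(y)\,\E_sQ_r(y)\,dy\,dr .
\end{equation}

\section{Strong a priori estimates}
\label{sec:apriori}

This section collects bounds on the kernels and on the moments of $Z$ and $\bar Z$.
Bounds of this kind go back to \cite{BG}. In particular, the two properties of $K$
in Lemma~\ref{lem:kernel} are versions on the circle of identities in the appendix
of \cite{BG}.

\subsection{Heat kernel estimates}

\begin{lemma}
\label{lem:kernel}
Assume the setting in Section~\ref{sec:setting}, let $\nabla^j$ be a product of
$j\le2$ operators $\nabla^\pm$, and let $K_t=\eps\nabla^+p_t\nabla^-p_t$. Then for
all $t\in(0,T]$ and $x,y\in\T$,
\begin{gather}
\label{eq:kernel}
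  |\nabla^jp_t(x,y)|\lesssim\ell_t^{-1-j}e^{-|x-y|/\ell_t},\qquad
  |(p_t-q_t)(x,y)|\lesssim\eps\,\ell_t^{-2}e^{-|x-y|/\ell_t},\\
\label{eq:K}
  \Big|\int_0^t\!\!\int K_u(x,y)\,dy\,du\Big|\lesssim\frac\eps{\ell_t},\qquad
  \int_0^\infty\!\!\int|K_u(x,y)|\,dy\,du\le0.98 .
\end{gather}
\end{lemma}

\begin{proof}
By periodization it suffices to prove \eqref{eq:kernel} on $\R$ with
$e^{-2|x-y|/\ell_t}$. There, for $x,y\in\eps\Z$,
\[
  p_t(x,y)=\frac1{2\pi}\int_{|k|\le\pi/\eps}
  \exp\big(\ii k(x-y)-t\eps^{-2}(1-\cos\eps k)\big)\,dk .
\]
Shift $k$ by $2\ii\operatorname{sgn}(x-y)/\ell_t$. The integrand becomes
$\lesssim e^{-2|x-y|/\ell_t-tk^2/5}$, and each difference quotient costs a factor
$\lesssim|k|+\ell_t^{-1}$. This proves the first bound. For $t\ge\eps^2$ make the
same shift in the Fourier integral of the Gaussian kernel. The two integrands differ
by $\lesssim t\eps^2(|k|+\ell_t^{-1})^4e^{-2|x-y|/\ell_t-tk^2/5}$. Together with the
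Gaussian tail $|k|>\pi/\eps$, this bounds the difference of the kernels at lattice
points by a multiple of $\eps^2\ell_t^{-3}e^{-2|x-y|/\ell_t}$. Moving the arguments
within their cells changes the Gaussian kernel by
$\lesssim\eps\ell_t^{-2}e^{-2|x-y|/\ell_t}$. For $t<\eps^2$ each of $p_t$ and $q_t$
satisfies the second bound.

For \eqref{eq:K} let $\|\cdot\|$ be the norm of $L^2(\T)$ in $y$. We have
\[
  \tfrac{d}{du}\|p_u\|^2=-\|\nabla^\pm p_u\|^2,\quad
  \tfrac{d}{du}\|\nabla^+p_u\|^2=-\|\Delta_\eps p_u\|^2,\quad
  \|p_0\|^2=\eps^{-1},\quad\|\nabla^+p_0\|^2=2\eps^{-3}.
\]
From $2ab=(a+b)^2-a^2-b^2$ we get
$\int_0^t\!\int K_u=\eps\|p_t\|^2-\frac12\eps^3\|\nabla^+p_t\|^2$, which is
$O(\eps/\ell_t)$. From $2|ab|=a^2+b^2-(|a|-|b|)^2$ we get
\[
  \int_0^\infty\!\!\int|K_u|\le1-\frac\eps2\int_0^\infty\!\!\int
  \big(|\nabla^+p_u|-|\nabla^-p_u|\big)^2 .
\]
For $u\le\eps^2/10$ the walk is at its starting point with probability at least
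$0.9$. On a neighbouring cell the two gradients then differ in modulus by at least
$0.7\eps^{-2}$, so the subtracted term exceeds $0.02$.
\end{proof}

\subsection{Moment estimates}

Let $k$ be predictable, possibly after enlarging the filtration by $\sigma(\xi)$,
and let $I=\int_s^t\langle k_r,dM_r\rangle$. For $p\ge2$ the Burkholder--Rosenthal
inequality (see, e.g., \cite{MR}) states that
$\E|I|^p\lesssim\E\langle I\rangle^{p/2}+\E\sum|\text{jumps of }I|^p$. The last term
is $\lesssim\eps^{3(p-2)/2}\int_s^t\!\int\|Z_r\Pi k_r\|_p^p$. Minkowski's and
Young's inequalities thus give
\begin{equation}
\label{eq:BR}
  \|I\|_p\lesssim\Big(\int_s^t\!\!\int\|Z_r(y)\Pi k_r(y)\|_p^2\,dy\,dr\Big)^{1/2}
  +\eps^{3/2}\sup_{r\in(s,t),\,y}\|Z_r(y)\Pi k_r(y)\|_p .
\end{equation}

\begin{lemma}
\label{lem:moments}
Assume the setting in Section~\ref{sec:setting} and let $I_t=Z_t-p_tZ_0$. Then for
all $0\le s\le t\le T$ and $x,y\in\T$,
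\begin{enumerate}[(i)]
\item $Z_t(x)$, $\bar Z_t(x)$, $Q_t(x)$, and $W_t(x)$ are $O(1)$;
\item $\E_s[Z_t(x)-\bar Z_t(x)]=O(\eps\ell_t^{-1}+\eps\ell_{t-s}^{-1/2})$;
\item $\E_s\nabla^\pm Z_t(x)=O(\ell_t^{-1}+\ell_{t-s}^{-1/2})$;
\item $I_t(x)-I_s(y)=O(|x-y|^{1/2}+|t-s|^{1/4}+\eps^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\mu(t)=\sup_{r\le t,x}\|Z_r(x)\|_p^2$ is finite, because
$|h_r(x)-h_0(x)|$ is at most twice a Poisson variable. By \eqref{eq:mild},
\eqref{eq:kernel}, and \eqref{eq:BR},
$\mu(t)\lesssim1+\int_0^t(t-r)^{-1/2}\mu(r)\,dr+\eps\mu(t)$. We absorb the last term
and apply Gronwall's lemma. This bounds $Z$, and the rest of (i) follows.

For (ii) write
\[
  \E_s[Z_t-\bar Z_t]=(p_t-q_t)Z_0+g_t*(Z_0-\zeta)
  +\int_0^s\langle p_{t-r}-q_{t-r},dM_r\rangle .
\]
The first two terms are $O(\eps/\ell_t)$ by \eqref{eq:kernel} and
\eqref{eq:initial}. By \eqref{eq:BR} the third is of order
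$(\int_{t-s}^t\eps^2\ell_u^{-3}du)^{1/2}+\eps^{5/2}\ell_{t-s}^{-2}
\lesssim\eps\ell_{t-s}^{-1/2}$. The same computation with $\nabla^\pm p$ in place of
$(p-q)/\eps$ proves (iii). For (iv) it suffices to take $x,y\in\Lambda$. By
\eqref{eq:kernel} and $\partial_up_u=\frac12\Delta_\eps p_u$,
\begin{align*}
  \|p_u(x,\cdot)-p_u(y,\cdot)\|^2&\lesssim\min\{\ell_u^{-1},|x-y|^2\ell_u^{-3}\},\\
  \|p_{u+d}(x,\cdot)-p_u(x,\cdot)\|^2&\lesssim\min\{\ell_u^{-1},d^2\ell_u^{-5}\}.
\end{align*}
The integrals over $u$ are $\lesssim|x-y|$ and $\lesssim\sqrt d$. Moreover,
$\int_0^d\|p_u\|^2du\lesssim\sqrt d$, and the last term of \eqref{eq:BR} is
$\lesssim\eps^{1/2}$.
\end{proof}

\section{Weak distance between the bracket of WASEP and its integrated counterpart}
\label{sec:defect}

Proposition~\ref{prop:defect} below estimates the defect $Q-\bar Z^2$ in conditional
mean. Its proof rests on a weak regularity result for $Z^2$, in which the exponents
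of Lemma~\ref{lem:moments}(iv) are doubled. The self-consistent inequality for $W$
in the proof follows Bertini \& Giacomin~\cite{BG}; we need it with the full power
of $\eps$.

\subsection{Weak regularity of the squared G\"artner transform}

\begin{lemma}
\label{lem:weakreg}
Assume the setting in Section~\ref{sec:setting}. Then for all
$0\le s\le r\le t\le T$ and $x,y\in\Lambda$,
\[
  \E_s\big[Z_t(x)^2-Z_r(y)^2\big]=O\big(L\,(|x-y|+\sqrt{t-r})/\ell_{r-s}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:product},
\[
  \E_s[Z_r(y)^2]=(p_{r-s}Z_s(y))^2+\int_s^r\!\!\int p_{r-u}(y,v)^2\,\E_sQ_u(v)\,dv\,du .
\]
The discrete gradient of the first term is $O(\ell_{r-s}^{-1})$, and that of the
second is of order $\int_0^T\ell_u^{-2}du\lesssim L$. When $r$ is replaced by $t$,
the first term changes by $O(\min\{1,(t-r)\ell_{r-s}^{-2}\})$. Since
$\int|\partial_up_u^2|\,dv\lesssim\ell_u^{-3}$, the change of the second is of order
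\[
  \int_r^t\ell_{t-u}^{-1}\,du+\int_r^t\!\!\int_s^r\ell_{w-u}^{-3}\,du\,dw
  \lesssim\sqrt{t-r}.\qedhere
\]
\end{proof}

\subsection{Conditional estimate for the defect}

\begin{proposition}
\label{prop:defect}
Assume the setting in Section~\ref{sec:setting}. Then for all $t\in[\eps,T]$,
$s\in[t/2,t]$, and $x\in\T$,
\[
  \E_s\big[Q_t(x)-\bar Z_t(x)^2\big]=O\Big(\frac{\eps L^2}{\ell_{t-s}}+\frac\eps t\Big).
\]
\end{proposition}

\begin{proof}
We split $Q-\bar Z^2=(Z^2-\bar Z^2)+(A-Z^2)+\ch W$. By \eqref{eq:product},
\eqref{eq:kernel}, and Lemma~\ref{lem:moments}(ii),
\begin{align*}
  \E_s[Z_t^2-\bar Z_t^2]
  &=(\E_sZ_t)^2-(\E_s\bar Z_t)^2+\int_s^t\!\!\int(p_{t-r}^2-q_{t-r}^2)\,\E_sQ_r\\
  &=O\big(\eps\ell_{t-s}^{-1}+\eps L\big).
\end{align*}
Lemma~\ref{lem:weakreg} and \eqref{eq:QWA} give
$\E_s[A_t-Z_t^2]=O(\eps L/\ell_{t-s})$. It remains to treat $W$.

Let $d\in[0,t-s]$, $r=s+d$, and $x\in\Lambda$. By \eqref{eq:product} and
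\eqref{eq:QWA},
\begin{multline}
\label{eq:W}
  \E_sW_r(x)=\eps\,\E_s\nabla^+Z_r(x)\,\E_s\nabla^-Z_r(x)\\
  +\int_0^d\!\!\int K_u(x,y)\,\E_s\big[A_{r-u}(y)+\ch W_{r-u}(y)\big]\,dy\,du .
\end{multline}
The first term is $O(\eps/t+\eps/\ell_d)$ by Lemma~\ref{lem:moments}(iii) and
$r\ge t/2$. Consider the term with $A$, and recall that
$|K_u(x,y)|\lesssim\eps\ell_u^{-4}e^{-|x-y|/\ell_u}$. The range $u>d/2$ contributes
$O(\eps/\ell_d)$. In the range $u\le d/2$ we replace $\E_sA_{r-u}(y)$ by
$\E_sA_r(x)$. By Lemma~\ref{lem:weakreg} the error is of order
\[
  \int_0^d\eps\ell_u^{-3}\,\frac{L\ell_u}{\ell_d}\,du\lesssim\frac{\eps L^2}{\ell_d},
\]
and what remains is $O(\eps/\ell_d)$ by the first part of \eqref{eq:K}.

Fix $p$ and put $v(d)=\sup_x\|\E_sW_{s+d}(x)\|_p$ and
$k(u)=\ch\int|K_u(0,y)|\,dy$. We have shown that
\[
  v(d)\le\phi(d)+\int_0^dk(u)v(d-u)\,du,\qquad
  \phi(d)=C\min\{1,\eps/t+\eps L^2/\ell_d\}.
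\]
The minimum with $1$ is permitted because $v\lesssim1$. For large $N$ we have
$\int_0^Tk\le0.99$ and $\int_u^Tk\lesssim\eps/\ell_u$. Iteration gives
$v(d)\le\phi(d)+\sum_{n\ge1}\int_0^dk^{*n}(u)\phi(d-u)\,du$. The range $u\le d/2$
contributes at most $100\,\phi(d/2)$. If a sum of $n$ variables exceeds $d/2$, then
one of them exceeds $d/(2n)$. Hence
\[
  \int_{d/2}^dk^{*n}\le n\,0.99^{n-1}\int_{d/(2n)}^Tk
  \lesssim n^{3/2}\,0.99^{n}\,\eps/\ell_d .
\]
Summing over $n$ yields $v(d)\lesssim\eps/t+\eps L^2/\ell_d$.
\end{proof}

\section{Weak convergence rates for smooth test functions}
\label{sec:weak}

In this section we derive weak order one, up to a logarithm, from
Proposition~\ref{prop:defect}. We interpolate between the two models by pairing
$\bar Z$ with a backward solution of \eqref{eq:SHE}. The differentiation of this
pairing is the usual duality computation; cf.\ \cite[Section~4.4]{EK}.

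\subsection{Setting}
\label{sec:setting_weak}

Assume the setting in Section~\ref{sec:setting}. For $i\le m$ and $t<T_i$ let $Y^i$
solve the backward It\^o equation
\begin{equation}
\label{eq:Y}
  Y^i_t(y)=g_{T_i-t}(y-x_i)+\int_t^{T_i}\!\!\int g_{r-t}(y-v)Y^i_r(v)\,\xi(dr,dv),
\end{equation}
and let $Y_t^i=0$ for $t\ge T_i$. Put $\tau_t=\min_i|T_i-t|$ and
$\mathcal G_s=\mathcal F_s\vee\sigma(\xi)$, and define $S_t\in\R^m$ by
\[
  S^i_t=\langle\bar Z_t,Y^i_t\rangle\quad(t<T_i),\qquad
  S^i_t=Z_{T_i}(x_i)\quad(t\ge T_i).
\]
Let $\psi\in C^3(\R^m,\mathbb C)$ have all partial derivatives of orders $1$, $2$,
and $3$ bounded by $1$.

\subsection{Interpolation between WASEP and the stochastic heat equation}

\begin{lemma}
\label{lem:Y}
Assume the setting in Section~\ref{sec:setting_weak}, let $d=T_i-t>0$, and let
$p\ge2$. Then $\langle\zeta,Y^i_0\rangle=\cZ_{T_i}(x_i)$ almost surely and
\[
  \|Y^i_t(y)\|_p\lesssim g_d(y-x_i),\qquad
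  \int\|Y^i_t(y)-\Pi Y^i_t(y)\|_p^2\,dy\lesssim\eps\,d^{-1/2}\ell_d^{-1}.
\]
\end{lemma}

\begin{proof}
The two sides of the identity have the same chaos expansion. For $u\le T$ the
functions $g_u^2$ and $u^{-1/2}g_{u/2}$ are comparable, and hence
\[
  \int g_{d-u}(y-v)^2g_u(v-x_i)^2\,dv\lesssim\Big(\frac d{u(d-u)}\Big)^{1/2}g_d(y-x_i)^2 .
\]
By the Burkholder--Davis--Gundy inequality and induction, the squared $L^p$-norm of
the $n$-th Picard increment of \eqref{eq:Y} is at most
$C^{n+1}(n!)^{-1/2}g_d(y-x_i)^2$. This proves the first bound. Next,
$\|(1-\Pi)g_u(\cdot-v)\|^2\lesssim b(u):=u^{-1/2}\min\{1,\eps^2/u\}$. Applying
$1-\Pi$ to \eqref{eq:Y} bounds the integral in the statement by a multiple of
$b(d)+\int_0^db(u)(d-u)^{-1/2}du\lesssim\eps d^{-1/2}\ell_d^{-1}$.
\end{proof}

Thus $S_0=(\cZ_{T_i}(x_i))_i$, $S_T=(Z_{T_i}(x_i))_i$, and $S_t=O(1)$. For $t<T_i$
we have $\|S^i_t-\E_t\bar Z_{T_i}(x_i)\|_2\lesssim(T_i-t)^{1/4}$ by \eqref{eq:Y}.
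Hence the left limit in $L^2(\P)$ is $S^i_{T_i-}=\bar Z_{T_i}(x_i)$.

\begin{lemma}
\label{lem:interpolation}
Assume the setting in Section~\ref{sec:setting_weak}. On every interval $[t',t'']$
with $T_1,\dots,T_m\notin(t',t'']$ the function $t\mapsto\E[\psi(S_t)]$ is absolutely
continuous, with derivative
\begin{equation}
\label{eq:rate}
  \frac12\sum_{i,j}\int\E\big[\partial_{ij}\psi(S_t)\,Y^i_tY^j_t\,(Q_t-\bar Z_t^2)\big]dy
  +O\big(\eps\tau_t^{-1/2}\ell_{\tau_t}^{-1}+\eps^{3/2}\ell_{\tau_t}^{-2}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $s\le t$ in the interval let
$S^i(s,t)=\langle g_{t-s}*\bar Z_s,Y^i_t\rangle$ if $T_i>t$, and let
$S^i(s,t)=S^i_t$ otherwise. Given $\xi$, the process $r\mapsto S^i(r,t)$ is a
martingale on $[s,t]$ with differential $\langle g_{t-r}*Y^i_t,dM_r\rangle$. Given
the particle system, $r\mapsto S(s,r)$ is a continuous backward martingale on
$[s,t]$ with covariation density $\int(g_{r-s}*\bar Z_s)^2Y^i_rY^j_r\,dy$. We apply
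It\^o's formula to both differences in
\[
  \psi(S_t)-\psi(S_s)=\big[\psi(S(t,t))-\psi(S(s,t))\big]-\big[\psi(S(s,s))-\psi(S(s,t))\big],
\]
take expectations, and sum over a partition. For fixed $N$, the fields $\bar Z$ and
$Y^i$ are continuous in time in every $L^p(\P)$ on the interior of the interval. So
dominated convergence applies as the mesh tends to zero. Expanding the jump terms to
second order, we find the derivative
\[
  \frac12\sum_{i,j}\int\E\big[\partial_{ij}\psi(S_t)
  \big(\Pi Y^i_t\,\Pi Y^j_t\,Q_t-Y^i_tY^j_t\bar Z_t^2\big)\big]dy+\rho_t ,
\]
where
\[
  |\rho_t|\lesssim\sum_i\sum_{x\in\Lambda}\eps^{-2}\,\E\big|\eps\lambda Z_t(x)\Pi Y^i_t(x)\big|^3
  \lesssim\eps^{3/2}\ell_{\tau_t}^{-2}.
\]
As $Q_t$ is a step function,
$\int(Y^iY^j-\Pi Y^i\Pi Y^j)Q=\int(Y^i-\Pi Y^i)(Y^j-\Pi Y^j)Q$. The second bound of
Lemma~\ref{lem:Y} now gives \eqref{eq:rate}.
\end{proof}

\begin{lemma}
\label{lem:dyadic}
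Assume the setting in Section~\ref{sec:setting_weak}. Let $t\in[\eps,T]$, let $n$ be
the least integer with $2^{-n}t\le\eps^2$, let $d_k=2^{-k}t$ for $1\le k\le n$, and
let $d_{n+1}=0$. Let $S\in\{S_t,S_{t-}\}$, let $F$ be a first or second partial
derivative of $\psi$, let $X$ be $\mathcal F_t$-measurable, and let $\Xi$ be
$\sigma(\xi)$-measurable. Then
\[
  \big|\E[F(S)\,\Xi X]\big|\lesssim\|\Xi\|_4\Big(\|\E_{t/2}X\|_4
  +\sum_{k=1}^n\frac{\ell_{d_k}}{(\ell_{d_k}+\sqrt{\tau_t})^{1/2}}\,\|\E_{t-d_{k+1}}X\|_4\Big).
\]
\end{lemma}

\begin{proof}
We claim for $d\in[0,t]$ that
\begin{equation}
\label{eq:increment}
  S-\E[S|\mathcal G_{t-d}]=O\big(\ell_d(\ell_d+\sqrt{\tau_t})^{-1/2}\big).
\end{equation}
If $T_i>t$, the $i$-th coordinate of the left-hand side is
$\int_{t-d}^t\langle g_{t-r}*Y^i_t,dM_r\rangle$. By Lemma~\ref{lem:Y} we have
$\Pi(g_{t-r}*Y^i_t)=O(q_{T_i-r}(x_i,\cdot))$. So \eqref{eq:BR} gives the bound
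\[
  \Big(\int_0^d\ell_{\tau_t+u}^{-1}\,du\Big)^{1/2}+\eps^{3/2}\ell_{\tau_t}^{-1}
  \lesssim\ell_d(\ell_d+\sqrt{\tau_t})^{-1/2}.
\]
If $T_i\le t$, the coordinate vanishes unless $d>t-T_i\ge\tau_t$, and in that case it
is $O(\ell_d^{1/2})$ by \eqref{eq:mild} and \eqref{eq:BR}. This proves
\eqref{eq:increment}.

Let $S^{(k)}=\E[S|\mathcal G_{t-d_k}]$, so that $S^{(n+1)}=S$, and write
\[
  F(S)=F(S^{(1)})+\sum_{k=1}^n\big[F(S^{(k+1)})-F(S^{(k)})\big].
\]
The $k$-th bracket and $\Xi$ are $\mathcal G_{t-d_{k+1}}$-measurable, and
$\E[X|\mathcal G_s]=\E_sX$ by independence. Hence $X$ may be replaced by
$\E_{t-d_{k+1}}X$ in the $k$-th term, and by $\E_{t/2}X$ in the first term. Since $F$
is bounded and Lipschitz, H\"older's inequality and \eqref{eq:increment} finish the
proof.
\end{proof}

\subsection{Weak convergence result}

\begin{proposition}
\label{prop:weak}
Assume the setting in Section~\ref{sec:setting_weak}. Then
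\[
  \big|\E\big[\psi\big((Z_{T_i}(x_i))_i\big)\big]-\E\big[\psi\big((\cZ_{T_i}(x_i))_i\big)\big]\big|
  \lesssim\eps L^3 .
\]
\end{proposition}

\begin{proof}
We have to integrate \eqref{eq:rate} and to add the jumps of $\E[\psi(S_t)]$ at the
times $T_i$. The error term in \eqref{eq:rate} has integral $\lesssim\eps L$. The
main term is $\lesssim1$ for $t\le\eps$. For $t\ge\eps$ we apply
Lemma~\ref{lem:dyadic} with $X=Q_t(y)-\bar Z_t(y)^2$ and $\Xi=Y^i_t(y)Y^j_t(y)$. Here
$\int\|\Xi\|_4\,dy\lesssim\tau_t^{-1/2}$, $n\lesssim L$,
$\ell_{d_{k+1}}\ge\frac12\ell_{d_k}$, and $\sum_k\ell_{d_k}\lesssim\sqrt t$.
Proposition~\ref{prop:defect} therefore bounds the main term by a multiple of
\[
  \tau_t^{-1/2}\Big(\frac{\eps L^2}{\sqrt t}+\frac\eps t
  +\tau_t^{-1/4}\Big(\eps L^3+\frac\eps{\sqrt t}\Big)\Big).
\]
The integral of this over $[\eps,T]$ is $\lesssim\eps L^3$.

Now let $t\in\{T_1,\dots,T_m\}$ and put $X_i=Z_t(x_i)-\bar Z_t(x_i)$ for those $i$
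with $T_i=t$. By Lemma~\ref{lem:moments}(ii) we have
$\E_{t-d}X_i=O(\eps\ell_d^{-1/2})$, and in particular $X_i=O(\eps^{1/2})$. Thus
\[
  \E[\psi(S_t)-\psi(S_{t-})]=\sum_{i\colon T_i=t}\E[\partial_i\psi(S_{t-})X_i]+O(\eps).
\]
Lemma~\ref{lem:dyadic} with $\Xi=1$ and $\tau_t=0$ shows that this is $O(\eps L)$.
\end{proof}

\section{Regularity of the law of WASEP on the lattice scale}
\label{sec:smooth}

The aim of this section is Proposition~\ref{prop:high}, which states that the
characteristic function of $\bH^\eps$ is negligible at all high frequencies of the
lattice $\Gamma$. The section does not use Sections~\ref{sec:defect} and
\ref{sec:weak}.

\subsection{Setting}
\label{sec:setting_smooth}

Assume the setting in Section~\ref{sec:setting} with $T_1<\dots<T_m$, and let
$\kappa\in(0,\frac1{10})$ and $t_0=T_1/4$. For a height function $h$ let
$\eta(x)=h(x)-h(x-\eps)$. Let $\nu$ be the uniform distribution on
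$\{\eta\in\{-1,1\}^\Lambda\colon\sum\eta=0\}$. It is invariant for the process
$(\eta_t)$. In this section $\|\cdot\|$ is the norm of $L^2(\nu)$.

Let $\sigma_x$ replace $h(x)$ by $h(x-\eps)+h(x+\eps)-h(x)$. This map flips a corner
at $x$, fixes a slope, and exchanges $\eta(x)$ and $\eta(x+\eps)$. In particular, it
preserves $\nu$. The generator of $(h_t)$ is
$\cL F=\sum_xr_x\,(F\circ\sigma_x-F)$, where $r_x\ge N^2/4$ at corners. We denote its
semigroup by $P_t$ and put
\begin{equation}
\label{eq:dirichlet}
  \cD(F)=\nu\Big(\sum_xr_x|F\circ\sigma_x-F|^2\Big)\ge\frac{N^2}4\sum_x\|F\circ\sigma_x-F\|^2
\end{equation}
whenever the integrands depend on $\eta$ only. Let $\mathbb G$ be the set of all
$\eta$ with $|h(x)-h(y)|\le\eps^{-\kappa}(|x-y|/\eps)^{1/2}$ for all
$x,y\in\Lambda$, and let $\mathcal E$ be the event that $\eta_t\in\mathbb G$ for all
$t\in[t_0,2t_0]$.

\subsection{A priori bounds for the height function}

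Let $\mathcal R$ be the event that the clocks of each site ring at most $L^2$ times
in each interval $[k\eps^2,(k+1)\eps^2]$ with $0\le k\le T/\eps^2$. By Poisson tail
bounds, $\mathcal R$ is overwhelming. The proof of the next lemma adapts the
positivity argument of Mueller~\cite{Mueller}.

\begin{lemma}
\label{lem:negative}
Assume the setting in Section~\ref{sec:setting}. Then
$\sup_{t\le T,\,x}Z_t(x)^{-1}=O(1)$.
\end{lemma}

\begin{proof}
First let $Z_0$ be a zigzag with values $1$ and $e^{-\lambda}$. On the grid
$\eps^2\N_0\times\Lambda$, the term $\eps^{1/2}$ in Lemma~\ref{lem:moments}(iv) can
be dropped. Kolmogorov's criterion then shows that $\sup|I_t(x)|\,t^{-1/8}=O(1)$,
where the supremum is over grid points with $0<t\le T$. Also
$p_tZ_0\ge e^{-\lambda}$, and on $\mathcal R$ the height $H$ changes by at most
$2\lambda L^2+\eps$ between grid times. Hence for every $\rho\in(0,1)$ there is a
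$\delta>0$ such that, for large $N$,
\begin{equation}
\label{eq:halving}
  \P\Big(\inf_{t\le\delta,\,x}Z_t(x)<\tfrac12\Big)\le\rho .
\end{equation}

For general initial data let $\varrho_0=0$, and let $\varrho_{k+1}$ be the first time
after $\varrho_k$ at which $\min Z$ falls below $\frac12\min Z_{\varrho_k}$. The
function $Z_{\varrho_k}$ dominates $\min Z_{\varrho_k}$ times a zigzag as above with
the right parity. Height functions driven by the same clocks stay ordered. So
\eqref{eq:halving} and the strong Markov property give
$\P(\varrho_{k+1}-\varrho_k<\delta\,|\,\mathcal F_{\varrho_k})\le\rho$ on
$\{\varrho_k<\infty\}$. If $\varrho_k\le T$, at least $k-T/\delta$ of the first $k$
steps are shorter than $\delta$. Thus
$\P(\varrho_k\le T|\mathcal F_0)\le2^k\rho^{k-T/\delta}$. A jump lowers $Z$ by a
factor of at most $e^{2\lambda}\le2$, so $\inf_{t\le T,x}Z_t(x)\ge4^{-k}\min Z_0$ on
$\{\varrho_k>T\}$. The choice $\rho=4^{-p-1}$ and \eqref{eq:initial} bound the $p$-th
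moment.
\end{proof}

\begin{corollary}
\label{cor:good}
Assume the setting in Section~\ref{sec:setting_smooth}. Then $\mathcal E$ is
overwhelming.
\end{corollary}

\begin{proof}
For $t\in[t_0/2,2t_0]$ and $x,y\in\Lambda$ we have
$Z_t(x)-Z_t(y)=O(|x-y|^{1/2})$, by Lemma~\ref{lem:moments}(iv) and
\eqref{eq:kernel}. Markov's inequality, a union bound, and Lemma~\ref{lem:negative}
show that the following event is overwhelming: at all times of $\eps^2\N_0$ in this
interval, $\min Z_t\ge\eps^{\kappa/3}$ and
$|Z_t(x)-Z_t(y)|\le\eps^{-\kappa/3}|x-y|^{1/2}$ for all $x,y\in\Lambda$. At these
times $|h_t(x)-h_t(y)|\le\eps^{-2\kappa/3}(|x-y|/\eps)^{1/2}$. On $\mathcal R$ the
left-hand side changes by at most $4L^2$ between grid times.
\end{proof}

\subsection{A density bound away from equilibrium}

We use the logarithmic Sobolev inequality of Lee \& Yau~\cite{LY} in the following
form. There is a $C_0\in\R$ such that for all $n\in\N$, for the uniform measure $\mu$
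on the configurations in $\{-1,1\}^n$ with any given sum, and for all real functions
$g$,
\begin{equation}
\label{eq:LY}
  \Ent_\mu(g^2)\le C_0n^2\sum_{j=1}^{n-1}\mu\big((g^{j,j+1}-g)^2\big).
\end{equation}
Here $g^{j,j+1}$ is $g$ composed with the exchange of the coordinates $j$ and $j+1$.
The passage from a family of defective inequalities to a norm bound is the method of
Gross~\cite{Gross} and Davies \& Simon~\cite{DS}. We apply it to the process killed
outside $\mathbb G$.

\begin{lemma}
\label{lem:density}
Assume the setting in Section~\ref{sec:setting_smooth}. Then the density $\rho$ of the
measure $\P(\eta_{2t_0}\in\cdot\,,\,\mathcal E)$ with respect to $\nu$ satisfies
$\|\rho\|\le\exp(C\eps^{-2\kappa})$, with $C$ independent of $N$.
\end{lemma}

\begin{proof}
We first show for all $s\in(0,T]$ and all real $g$ supported in $\mathbb G$ that
\begin{equation}
\label{eq:LSI}
  \Ent_\nu(g^2)\le s\,\cD(g)+C\eps^{-2\kappa}s^{-1/2}\|g\|^2 .
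\end{equation}
Let $c_0>0$ satisfy $16C_0c_0^2\le1$ and $c_0^2T\le1$, and let
$n=\max\{1,\lfloor c_0N\sqrt s\rfloor\}$. Divide $\Lambda$ into arcs of lengths
$n_j\in[n,2n)$. Their number is $\lesssim s^{-1/2}$. Let $w=(w_j)$ be the vector of
the sums of $\eta$ over these arcs. Then
\[
  \Ent_\nu(g^2)=\nu\big(\Ent_{\nu(\cdot|w)}(g^2)\big)+\Ent_\nu\big(\nu(g^2|w)\big).
\]
The first term vanishes if $n=1$. Otherwise it is at most $s\cD(g)$, by
tensorization, \eqref{eq:LY}, and \eqref{eq:dirichlet}. The second term is at most
$\|g\|^2\max\log(1/\nu(w))$, where the maximum is over the values of $w$ on
$\mathbb G$. The standard entropy bound for binomial coefficients gives
\[
  \nu(w)\ge\prod_j2^{-n_j}\binom{n_j}{(n_j+w_j)/2}\ge\prod_j(n_j+1)^{-1}e^{-w_j^2/n_j},
\]
and $w_j^2\le\eps^{-2\kappa}n_j$ on $\mathbb G$. This proves \eqref{eq:LSI}.

For $t\in[0,t_0]$ let $\rho_t$ be the density at time $t_0+t$ of the process which is
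killed when it is outside $\mathbb G$ after time $t_0$. Then
$\partial_t\rho_t=\mathbf 1_{\mathbb G}\cL^*\rho_t$, $\nu(\rho_0)\le1$, and
$\rho_{t_0}=\rho$. For $q\in(1,2]$ and $a,b\ge0$, the weighted
arithmetic-geometric mean inequality implies
\[
  \tfrac1qa^q+\tfrac{q-1}qb^q-ab^{q-1}\ge\tfrac{q-1}q(a^{q/2}-b^{q/2})^2 .
\]
We use this with $a=\rho_t$ and $b=\rho_t\circ\sigma_x$, together with
$\nu(\cL\rho_t^q)=0$, and obtain
\[
  \nu(\rho_t^{q-1}\partial_t\rho_t)=\nu(\rho_t\,\cL\rho_t^{q-1})
  \le-\tfrac{q-1}q\,\cD(\rho_t^{q/2}).
\]
Now let $q=1+t/t_0$ and $\Phi(t)=\log\|\rho_t\|_{L^q(\nu)}$. For $t>0$ the support of
$\rho_t$ is a fixed subset of $\mathbb G$, and
\[
  \Phi'(t)\le\frac1{\nu(\rho_t^q)}\Big(\frac{\Ent_\nu(\rho_t^q)}{t_0q^2}
  -\frac t{t_0q}\,\cD(\rho_t^{q/2})\Big)\le\frac{C\eps^{-2\kappa}}{t_0\sqrt t},
\]
by \eqref{eq:LSI} with $s=t$. Since $\Phi(0)\le0$, integration proves the claim.
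\end{proof}

\subsection{Decay of the Fourier modes of the height}

We say that a complex function $F$ of height functions has \emph{twist}
$\theta\in\R$ if $F(h+2)=e^{2\ii\theta}F(h)$. Then $|F|$ and $|F\circ\sigma_x-F|$
depend on $\eta$ only. The semigroup $P_t$ preserves the twist, and twists add under
multiplication. The next proof is a comparison along paths in the spirit of Diaconis
\& Saloff-Coste~\cite{DSC}, here along paths which wind around the circle.

\begin{lemma}
\label{lem:twist}
Assume the setting in Section~\ref{sec:setting_smooth} and let $F$ have twist
$\theta$. Then $\|P_tF\|\le\exp(-\frac1{16}Nt\sin^2\theta)\,\|F\|$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $x\ne y$ in $\Lambda$. The word
$\sigma_x\sigma_{x+\eps}\cdots\sigma_{y-\eps}\cdots\sigma_{x+\eps}\sigma_x$ exchanges
$\eta(x)$ and $\eta(y)$. It adds $\eta(y)-\eta(x)$ to $h$ on the arc
$\{x,\dots,y-\eps\}$ and leaves $h$ unchanged elsewhere. Afterwards apply the
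corresponding word along the complementary arc $\{y,\dots,x-\eps\}$. It restores
$\eta$ and adds the same number to $h$ on that arc. The composition is the map
$G(h)=h+\eta(y)-\eta(x)$, and it uses each $\sigma_z$ at most twice. Since every
$\sigma_z$ preserves $\nu$,
\begin{align*}
  4\sin^2\theta\;\nu\big(|F|^2\mathbf 1_{\eta(x)\ne\eta(y)}\big)
  &=\|F\circ G-F\|^2\\
  &\le\Big(2\sum_z\|F\circ\sigma_z-F\|\Big)^2\le\frac{16}N\,\cD(F).
\end{align*}
For every $\eta$, at least half of the pairs $x\ne y$ satisfy $\eta(x)\ne\eta(y)$.
Averaging over the pairs gives $\cD(F)\ge\frac N8\sin^2\theta\,\|F\|^2$. Finally,
$2\operatorname{Re}(\bar F\cL F)=\cL|F|^2-\sum_xr_x|F\circ\sigma_x-F|^2$ and the
invariance of $\nu$ give $\frac d{dt}\|P_tF\|^2=-\cD(P_tF)$.
\end{proof}

\begin{proposition}
\label{prop:high}
Assume the setting in Section~\ref{sec:setting_smooth} and let $n\in\N$. Then
$|\E[e^{\ii\vartheta\cdot\bH^\eps}]|\lesssim\eps^n$, uniformly over all
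$\vartheta\in[-\frac\pi{2\lambda},\frac\pi{2\lambda}]^m$ with
$|\vartheta|\ge\eps^{-2\kappa}$.
\end{proposition}

\begin{proof}
Let $\theta_j=\lambda\vartheta_j$ and $e_j(h)=e^{\ii\theta_jh(x_j)}$. Up to a
deterministic phase, $\E_{2t_0}[e^{\ii\vartheta\cdot\bH^\eps}]$ equals
$F(h_{2t_0})$, where
\[
  F=P_{T_1-2t_0}\big(e_1P_{T_2-T_1}(e_2\cdots P_{T_m-T_{m-1}}e_m)\big).
\]
The $j$-th semigroup acts on a function with twist
$\Theta_j=\theta_j+\dots+\theta_m$, and multiplication by $e_j$ preserves the norm.
With $\Theta_{m+1}=0$ we have
\[
  \tfrac2\pi|\theta_j|\le|\sin\theta_j|\le|\sin\Theta_j|+|\sin\Theta_{j+1}|,
\]
and $N\theta_j^2=\vartheta_j^2$. Lemma~\ref{lem:twist} thus gives
$\|F\|\le e^{-c_1|\vartheta|^2}$, where $c_1>0$ depends only on $T_1,\dots,T_m$. By
Lemma~\ref{lem:density},
\[
  \big|\E[e^{\ii\vartheta\cdot\bH^\eps}]\big|\le\P(\mathcal E^c)+\nu(\rho|F|)
  \le\P(\mathcal E^c)+\exp\big(C\eps^{-2\kappa}-c_1\eps^{-4\kappa}\big).
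\]
Corollary~\ref{cor:good} finishes the proof.
\end{proof}

\section{Weak convergence rates for arbitrary test functions}
\label{sec:LLT}

In this section Propositions~\ref{prop:weak} and \ref{prop:high} are combined by
Fourier inversion. We first record a well-known factorization and transfer
Proposition~\ref{prop:weak} to the heights.

Let $B_t=\xi([0,t]\times\T)$, and let $\cZ^\perp$ solve \eqref{eq:SHE} with the noise
$\xi-\dot B$, which is independent of the Brownian motion $B$. It\^o's product rule
and uniqueness for \eqref{eq:SHE} give
\begin{equation}
\label{eq:factor}
  \cZ_t=e^{B_t-t/2}\,\cZ^\perp_t .
\end{equation}
For distinct times, $\bH$ is thus the sum of the nondegenerate Gaussian vector
$(B_{T_i})_i$ and an independent vector. Hence
$|\E[e^{\ii\vartheta\cdot\bH}]|\le e^{-c_2|\vartheta|^2}$ for some $c_2>0$, and $\bH$
has a smooth density $f$ whose derivatives are bounded uniformly in $N$.

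\begin{corollary}
\label{cor:low}
Assume the setting in Section~\ref{sec:setting} and let $\kappa>0$. Then for all
$\vartheta\in\R^m$,
\[
  \big|\E[e^{\ii\vartheta\cdot\bH^\eps}]-\E[e^{\ii\vartheta\cdot\bH}]\big|
  \lesssim\eps^{1-4\kappa}(1+|\vartheta|)^3 .
\]
\end{corollary}

\begin{proof}
Let $\chi\colon\R\to[0,1]$ be smooth with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on
$[2,\infty)$. Put
$\psi_\vartheta(z)=\prod_jz_j^{\ii\vartheta_j}\chi(\eps^{-\kappa}z_j)$. Its
derivatives of order at most $3$ are $\lesssim\eps^{-3\kappa}(1+|\vartheta|)^3$, so
Proposition~\ref{prop:weak} gives the asserted bound for $\psi_\vartheta$. For
positive $z$ we have $|e^{\ii\vartheta\cdot\log z}-\psi_\vartheta(z)|=1-\psi_0(z)$.
For WASEP the expectation of $1-\psi_0$ is $\lesssim\eps$ by
Lemma~\ref{lem:negative}. For $\cZ$ it is then $\lesssim\eps^{1-4\kappa}$, by the
bound for $\psi_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
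We may assume that $N$ is large and that $\kappa$ is small. For $r\in\Gamma$,
\begin{align*}
  (2\lambda)^{-m}\P(\bH^\eps=r)&=(2\pi)^{-m}\int_{[-\pi/(2\lambda),\pi/(2\lambda)]^m}
  e^{-\ii\vartheta\cdot r}\,\E[e^{\ii\vartheta\cdot\bH^\eps}]\,d\vartheta,\\
  f(r)&=(2\pi)^{-m}\int_{\R^m}e^{-\ii\vartheta\cdot r}\,\E[e^{\ii\vartheta\cdot\bH}]\,d\vartheta .
\end{align*}
By Proposition~\ref{prop:high} and \eqref{eq:factor}, the region
$|\vartheta|\ge\eps^{-2\kappa}$ contributes $\lesssim\eps$ to both integrals. By
Corollary~\ref{cor:low}, the remaining parts differ by
$\lesssim\eps^{1-(10+2m)\kappa}$. As $\kappa$ is arbitrary, this proves (i).

The second derivatives of $f$ are bounded, so the midpoint rule gives
$\P([\bH]=r)=(2\lambda)^m(f(r)+O(\eps))$. By (i), therefore,
\[
  \sum_{r\in\Gamma,\,|r|\le\eps^{-\kappa}}\big|\P(\bH^\eps=r)-\P([\bH]=r)\big|
  \lesssim\eps^{1-(m+1)\kappa}.
\]
The event $\{|\bH^\eps|\le\eps^{-\kappa}\}$ is overwhelming by
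Lemmas~\ref{lem:moments} and \ref{lem:negative}. Both laws have total mass one, so
the same bound holds for the sum over all of $\Gamma$. This proves (ii).

Let $m=1$, let $r\in\R$, and let $r'$ be the largest point of $\Gamma$ with
$r'\le r$. By (ii),
\[
  \P(\bH^\eps\le r)-\P(\bH\le r)=\int_r^{r'+\lambda}f+O(\eps^{1-\kappa}).
\]
The interval of integration has length at most $\lambda$, with equality for
$r\in\Gamma$. Since $f$ is Lipschitz, (iii) follows.
\end{proof}

\section{Lower bounds for weak errors of WASEP}
\label{sec:lower}

We finally compute the first-order error of the second moment for flat initial data,
and deduce that the rate in \eqref{eq:LLT} is essentially sharp. The closed equation
for the two-point function used below is an instance of the duality of
Sch\"utz~\cite{Schuetz}.

\subsection{Setting}
\label{sec:setting_lower}

Assume the setting in Section~\ref{sec:setting} with the initial data of
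Section~\ref{sec:flat}, with $m=1$, and with $T_1=T$. For
$s\in\mathbb C\setminus(-\infty,0]$ let $R(s)=\sqrt s\tanh(\sqrt s/2)$.

\subsection{Expansion of the second moment}

\begin{proposition}
\label{prop:second}
Assume the setting in Section~\ref{sec:setting_lower}. There is a real analytic
function $\gamma\colon(0,\infty)\to\R$, not identically zero, such that for every
$T>0$,
\[
  \tfrac12\E\big[Z_T(0)^2+Z_T(\eps)^2\big]-\E\big[\cZ_T(0)^2\big]=\eps\gamma(T)+O(\eps^{3/2}).
\]
Its Laplace transform is $\hat\gamma(s)=(6s-5R)/\big(24s(R-\frac12)^2\big)$.
\end{proposition}

\begin{proof}
Let $w_t(r)=\int\E[Z_t(x)Z_t(x+r)]\,dx$ for $r\in\{0,\eps,\dots,1\}$. By
\eqref{eq:gaertner} and \eqref{eq:algebra},
\[
  \partial_tw=\Delta_\eps w\ \text{ for }0<r<1,\qquad
  w_t(0)=\ch\,w_t(\eps),\qquad w_t(r)=w_t(1-r),
\]
and $w_0(r)=1+(-1)^{r/\eps}\beta^2$. The values of $w$ at $0<r<1$ evolve under a
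symmetric matrix with quadratic form
$-\|\nabla^+w\|^2+\eps^{-1}(\ch-1)(w(\eps)^2+w(1-\eps)^2)$, where the gradient is
taken over interior bonds. By the discrete trace inequality, its spectrum is bounded
above uniformly in $N$.

Let $\mathcal C=\{s_0+ue^{\pm3\pi\ii/4}\colon u\ge0\}$. We choose $s_0$ so large that
$s_0-1$ bounds these spectra and that $|R-\frac12|\ge\frac14|s|^{1/2}$ on and to the
right of $\mathcal C$. The Laplace transform $\hat w$ then satisfies
$|\hat w(s,0)|\lesssim\eps^{-1/2}$ on $\mathcal C$, and
$w_T(0)=\frac1{2\pi\ii}\int_{\mathcal C}e^{sT}\hat w(s,0)\,ds$. The part $|s|>L^2$ of
this integral is $O(\eps^2)$. For $|s|\le L^2$ let $\omega$ be the solution of
$\cosh(\eps\omega)=1+\eps^2s/2$ which is close to $\sqrt s$. Then
\[
  \hat w(s,r)=\frac1s+\frac{(-1)^{r/\eps}\beta^2}{s+4\eps^{-2}}
  +b(s)\,\frac{\cosh(\omega(r-\frac12))}{\cosh(\omega/2)} .
\]
The middle term is $O(\eps^3)$, and the boundary condition gives
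\[
  b(s)=\frac{(\ch-1)/s+O(\eps^3)}{1-\ch\,[\cosh(\eps\omega)-\tanh(\omega/2)\sinh(\eps\omega)]} .
\]
Here $\ch-1=\frac\eps2+\frac{\eps^2}{24}+O(\eps^3)$, and the denominator equals
$\eps(R-\frac12)+\eps^2(\frac R2-\frac s2-\frac1{24})+O(\eps^3L^C)$. Therefore
\[
  \hat w(s,0)=\frac R{s(R-\frac12)}+\eps\hat\gamma(s)+O(\eps^{3/2}).
\]
On the other hand, $u(t)=\E[\cZ_t(0)^2]$ solves
$u(t)=1+\int_0^tg_{2(t-r)}(0)u(r)\,dr$, and $t\mapsto g_{2t}(0)$ has Laplace
transform $1/(2R)$. So the first term above is $\hat u(s)$. Both $\hat u$ and
$\hat\gamma$ are analytic and $O(1/|s|)$ to the right of $\mathcal C$, and can be
inverted along $\mathcal C$. The function
$\gamma(T)=\frac1{2\pi\ii}\int_{\mathcal C}e^{sT}\hat\gamma(s)\,ds$ is real analytic,
and it is not identically zero because $\hat\gamma$ is not.
\end{proof}

\subsection{Lower bounds for the local limit theorem}

\begin{corollary}
\label{cor:lower}
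Assume the setting in Section~\ref{sec:setting_lower}, and let $\delta_\eps$ be the
maximum over $x_1\in\{0,\eps\}$ of the left-hand side of \eqref{eq:LLT}. Then
$\eps^{1+\kappa}\lesssim\delta_\eps$ for every $\kappa>0$ and every $T$ outside the
discrete set $\{\gamma=0\}$.
\end{corollary}

\begin{proof}
By \eqref{eq:factor} we have $f(r)\lesssim e^{-pr}$ for every $p\ge0$, and
$|\E[e^{(2+\ii\vartheta)\bH}]|\lesssim e^{-T\vartheta^2/2}$. Poisson summation gives
\[
  2\lambda\sum_{r\in\Gamma}e^{2r}f(r)=\E[\cZ_T(0)^2]+O(\eps^2).
\]
Moreover, $\E[Z_T(x_1)^2]=\sum_{r\in\Gamma}e^{2r}\P(\bH^\eps=r)$. The terms with
$r>\kappa L/2$ contribute $O(\eps^2)$ to both sums, by the bound on $f$ and by
Lemma~\ref{lem:moments}(i). The remaining terms differ in total by
$\lesssim\eps^{-\kappa}\delta_\eps$. Proposition~\ref{prop:second} hence yields
$\eps|\gamma(T)|\lesssim\eps^{-\kappa}\delta_\eps+\eps^{3/2}$.
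\end{proof}

\begin{thebibliography}{99}

\bibitem{ACQ} G.~Amir, I.~Corwin, and J.~Quastel, Probability distribution of the free
energy of the continuum directed random polymer in $1+1$ dimensions.
\emph{Comm.\ Pure Appl.\ Math.} 64 (2011), 466--537.

\bibitem{BT} V.~Bally and D.~Talay, The law of the Euler scheme for stochastic
differential equations I. \emph{Probab.\ Theory Related Fields} 104 (1996), 43--60.

\bibitem{BG} L.~Bertini and G.~Giacomin, Stochastic Burgers and KPZ equations from
particle systems. \emph{Comm.\ Math.\ Phys.} 183 (1997), 571--607.

\bibitem{CJK} D.~Conus, A.~Jentzen, and R.~Kurniawan, Weak convergence rates of
spectral Galerkin approximations for SPDEs with nonlinear diffusion coefficients.
arXiv:1408.1108.

\bibitem{DJR} G.~Da Prato, A.~Jentzen, and M.~R\"ockner, A mild It\^o formula for
SPDEs. \emph{Trans.\ Amer.\ Math.\ Soc.} 372 (2019), 3755--3807.

\bibitem{DS} E.~B.~Davies and B.~Simon, Ultracontractivity and the heat kernel for
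Schr\"odinger operators and Dirichlet Laplacians. \emph{J.\ Funct.\ Anal.} 59 (1984),
335--395.

\bibitem{DT} A.~Dembo and L.-C.~Tsai, Weakly asymmetric non-simple exclusion process
and the Kardar--Parisi--Zhang equation. \emph{Comm.\ Math.\ Phys.} 341 (2016),
219--261.

\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste, Comparison theorems for reversible
Markov chains. \emph{Ann.\ Appl.\ Probab.} 3 (1993), 696--730.

\bibitem{EK} S.~N.~Ethier and T.~G.~Kurtz, \emph{Markov Processes: Characterization
and Convergence}. Wiley, 1986.

\bibitem{Gaertner} J.~G\"artner, Convergence towards Burgers' equation and propagation
of chaos for weakly asymmetric exclusion processes. \emph{Stochastic Process.\ Appl.}
27 (1988), 233--260.

\bibitem{GHS} M.~Gerencs\'er, Y.-S.~Hsu, and R.~Steele, The sharp rate of
probabilistically strong convergence to the KPZ equation. arXiv:2609.02755.

\bibitem{GK1} B.~Gess and V.~Konarovskyi, A quantitative central limit theorem for the
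simple symmetric exclusion process. arXiv:2408.01238.

\bibitem{GK2} B.~Gess and V.~Konarovskyi, Higher-order Gaussian approximations on path
space for the simple symmetric exclusion process. arXiv:2610.13308.

\bibitem{GJ} P.~Gon\c{c}alves and M.~Jara, Nonlinear fluctuations of weakly asymmetric
interacting particle systems. \emph{Arch.\ Ration.\ Mech.\ Anal.} 212 (2014), 597--644.

\bibitem{Gross} L.~Gross, Logarithmic Sobolev inequalities. \emph{Amer.\ J.\ Math.} 97
(1975), 1061--1083.

\bibitem{GuK} Y.~Gu and T.~Komorowski, KPZ on torus: Gaussian fluctuations.
\emph{Ann.\ Inst.\ Henri Poincar\'e Probab.\ Stat.} 60 (2024).

\bibitem{GP} M.~Gubinelli and N.~Perkowski, Energy solutions of KPZ are unique.
\emph{J.\ Amer.\ Math.\ Soc.} 31 (2018), 427--471.

\bibitem{HMW} R.~Huang, K.~Matetski, and H.~Weber, Scaling limit of a weakly
asymmetric simple exclusion process in the framework of regularity structures.
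arXiv:2505.00621.

\bibitem{JK} A.~Jentzen and R.~Kurniawan, Weak convergence rates for Euler-type
approximations of semilinear stochastic evolution equations with nonlinear diffusion
coefficients. arXiv preprint, January 2015; \emph{Found.\ Comput.\ Math.} 21 (2021),
445--536.

\bibitem{LY} T.-Y.~Lee and H.-T.~Yau, Logarithmic Sobolev inequality for some models of
random walks. \emph{Ann.\ Probab.} 26 (1998), 1855--1873.

\bibitem{MR} C.~Marinelli and M.~R\"ockner, On maximal inequalities for purely
discontinuous martingales in infinite dimensions. \emph{S\'eminaire de Probabilit\'es
XLVI}, Springer, 2014.

\bibitem{Mueller} C.~Mueller, On the support of solutions to the heat equation with
noise. \emph{Stochastics Stochastics Rep.} 37 (1991), 225--245.

\bibitem{RR} A.~R\"ollin and N.~Ross, Local limit theorems via Landau--Kolmogorov
inequalities. \emph{Bernoulli} 21 (2015), 851--880.

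\bibitem{SS} T.~Sasamoto and H.~Spohn, The crossover regime for the weakly asymmetric
simple exclusion process. \emph{J.\ Stat.\ Phys.} 140 (2010), 209--231.

\bibitem{Schuetz} G.~M.~Sch\"utz, Duality relations for asymmetric exclusion
processes. \emph{J.\ Stat.\ Phys.} 86 (1997), 1265--1287.

\end{thebibliography}
\end{document}
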